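\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cO{\mathcal O}\def\fp{\mathfrak p}\def\fm{\mathfrak m}
\def\U{\mathrm U}\def\SU{\mathrm{SU}}\def\PU{\mathrm{PU}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\diag{\mathrm{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{theorem3}{Theorem 3}

\title{Gates, heights and division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that the words in a finite set of unitary matrices can be almost as far apart as volume allows. For every $n$ we construct a dense subgroup of $\U(n)$ with a submultiplicative height, whose $N$ elements of bounded height lie at mutual distance $\gg N^{-1/n^2}$. This is optimal, and it yields a Khintchine theorem on $\U(n)$ with the exact threshold. Localizing at one prime gives finite gate sets in $\PU(n)$ whose separation exponent exceeds the pigeonhole bound by a factor of at most $1+1/n+\varepsilon$. For $n$ an odd prime these gates approximate almost every unitary at nearly the optimal rate, while their worst-case covering exponent lies, up to $\varepsilon$, between $2n/(n+1)$ and $2$. Thus the pigeonhole bound for separation and the spectral bound for covering are both asymptotically sharp.

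\paragraph{Mathematics Subject Classification 2020.} 11J83, 22E40; 11R52, 11F70, 81P68.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines, asymptotically in the dimension, how well separated the words in a dense subgroup of a unitary group can be. The same construction shows that the factor $2$ which spectral methods lose in passing from almost every point to every point cannot be lowered uniformly in the dimension.

Diophantine approximation in a non-abelian compact group has developed along two lines. Gamburd, Jakobson and Sarnak \cite{GJS} observed that distinct words in matrices with algebraic entries are at most exponentially close, a property on which the spectral gap theorem of Bourgain and Gamburd \cite{BG} rests. Lubotzky, Phillips and Sarnak \cite{LPS} used the Ramanujan conjecture to produce rotations whose words fill the group very efficiently, now known as golden gates \cite{Sa,PS}. Each line comes with an exponent.

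By a \emph{gate set} we mean a finite symmetric subset $S\ni1$ of $\PU(n)$, $n\ge2$, which generates a dense subgroup. Let $S^k$ be the set of products of $k$ elements of $S$, let $N_k=\#S^k$, and put $d=n^2-1$.\medskip

\textbf{Separation}: If $\delta_k$ is the least distance between distinct elements of $S^k$, we set
\[
\sigma(S)=\limsup_{k\to\infty}\frac{d\log(1/\delta_k)}{\log N_k}.
\]
The pigeonhole principle gives $\sigma(S)\ge1$. For independent random points the corresponding exponent is $2$.\smallskip

\textbf{Covering}: If $\rho_k$ is the covering radius of $S^k$, we set
\[
\kappa(S)=\limsup_{k\to\infty}\frac{\log N_k}{d\log(1/\rho_k)}.
\]
The \emph{almost covering exponent} $\kappa_0(S)$ is the infimum of the $\alpha>0$ for which the Haar measure of the $N_k^{-1/(\alpha d)}$-neighborhood of $S^k$ tends to $1$. One has $1\le\kappa_0\le\kappa$.\medskip

The golden gates in $\PU(2)$ satisfy $\sigma\le3/2$, $\kappa_0=1$ and $4/3\le\kappa\le2$ (see \cite{Sa,PS}). The lower bound for $\kappa$ goes back to Harman \cite{Ha}, and it is the true value under a twisted form of Linnik's conjecture \cite{BKS}. Golden gates in some larger unitary groups are constructed in \cite{EP,DEP}, and the factor $2$ between almost every point and every point is a general feature of the spectral method \cite{GGN1}. Exact separation exponents are known for generic subgroups of nilpotent Lie groups \cite{ABRS}. In the compact case we know of no earlier gate set with $\sigma<3/2$.

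This leaves two questions. Can $\sigma$ come arbitrarily close to $1$? Can $\kappa$ come arbitrarily close to $2$ for gates to which the Ramanujan bound applies? We answer both in the affirmative. The starting point is a non-commutative Farey sequence, for which the pigeonhole bound is attained up to a constant.

\begin{theorem1}
For every $n\ge1$ there are a dense subgroup $\Lambda\subset\U(n)$ and a function $H:\Lambda\to[1,\infty)$, with $H(\gamma^{-1})=H(\gamma)$ and $H(\gamma\gamma')\le H(\gamma)H(\gamma')$, such that:
\begin{enumerate}
\item[(i)] The number $N(X)$ of elements of height at most $X$ satisfies $N(X)\asymp X^n$, and these elements are at mutual distance $\gg N(X)^{-1/n^2}$.
\item[(ii)] Let $\psi>0$ be non-increasing. The set of $u\in\U(n)$ such that $\|u-\gamma\|<\psi(H(\gamma))$ for infinitely many $\gamma\in\Lambda$ has measure $0$ or $1$ according as $\int_1^\infty X^{n-1}\psi(X)^{n^2}dX$ converges or diverges.
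\end{enumerate}
\end{theorem1}

For spheres, and so for $\U(1)$ and $\SU(2)$, the analogue of (ii) is due to Kleinbock and Merrill \cite{KM}. For semisimple groups, Ghosh, Gorodnik and Nevo \cite{GGN2} obtain theorems of this type from bounds towards the Ramanujan conjecture, with a loss in the exponent. The proof of Theorem 1 uses no automorphic forms. The group $\Lambda$ is the unitary group of a division algebra $D$, and the comparison with rational numbers is as follows.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|c}
\textbf{Farey fractions} & \textbf{Unitary elements of $D$}\\ \hline
$\Q/\Z\subset\R/\Z$ & $\Lambda\subset\U(n)$\\
Denominator $q$ & Height $H(\gamma)$\\
A non-zero integer has size $\ge1$ & A non-zero element of $D$ is invertible\\
$|a/q-a'/q'|\ge(qq')^{-1}$ & $\|\gamma-\gamma'\|\gg(H(\gamma)H(\gamma'))^{-1/2n}$\\
$X^2$ points at spacing $X^{-2}$ & $X^n$ points at spacing $X^{-1/n}$
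\end{tabular}
\end{center}

The group $\Lambda$ is not finitely generated. Allowing a single prime in the denominators produces gate sets, at a cost which vanishes as $n$ grows.

\begin{theorem2}
For every $n\ge2$ and $\varepsilon>0$ there is a gate set $S\subset\PU(n)$, represented by matrices with algebraic entries, such that
\[
\sigma(S)\le(1+\varepsilon)\,\frac{n+1}{n}.
\]
Hence the infimum of $\sigma$ over all gate sets in $\PU(n)$ lies in $[1,1+1/n]$.
\end{theorem2}

The inequality which separates the words also keeps them far from the identity, and so creates a large hole.

\begin{theorem3}
The gate sets constructed in Theorem 2 have the following properties.
\begin{enumerate}
\item[(i)] One has $\kappa(S)\ge\dfrac1{1+\varepsilon}\cdot\dfrac{2n}{n+1}$.
\item[(ii)] If $n$ is an odd prime, then $\kappa_0(S)\le1+\varepsilon$ and $\kappa(S)\le2(1+\varepsilon)$.
\end{enumerate}
\end{theorem3}

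The idea of using a division algebra to exclude the eigenvalue $1$ from a group of rotations is due to Deligne and Sullivan \cite{DS}, and it reappears in unitary space-time coding \cite{Og}. The constant $2n/(n+1)$ has already occurred at finite places. It is the ratio of the worst-case exponent to the average exponent in the lifting theorem of Kamber and Varj\'u for $\SL_n(\Z/q\Z)$ \cite{KV}. Its values $3/2$ and $8/5$ are the girth constants of the recent graphs of \cite{Gi1,Gi2}, the second of which come from a division algebra of degree four with unitary involution. We owe to that work the idea that such algebras improve on quaternions. A girth bound needs a tree, and hence a group of rank one. No such restriction applies to gates, and this allows $n$ to grow.

Theorems 2 and 3 are sharp in the limit $n\to\infty$. We do not determine the best exponents for gate sets in a fixed $\PU(n)$, and for $n=2$ we recover the known bounds. Theorem 3(ii) is the only statement that depends on known cases of the Ramanujan conjecture, recalled in Fact \ref{ramanujan}.

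In section \ref{sec-rational} we construct $\Lambda$ and prove Theorem 1(i). Section \ref{sec-khintchine} deduces Theorem 1(ii). The gate sets are defined in section \ref{sec-gates}, and their covering properties are the subject of section \ref{sec-cover}.

\section{Notations}

We write $\|\cdot\|$ for the operator norm on $M_n(\C)$ and $x^\dagger$ for the conjugate transpose. The distance on $\PU(n)$ is $\operatorname{dist}(u,v)=\min_{|z|=1}\|u-zv\|$. Invariant probability measures are denoted by $\mu$. In $\U(n)$, $\SU(n)$ and $\PU(n)$, an open ball of radius $r\le1$ has measure $\asymp r^{\dim}$. Implied constants depend only on $n$ and on the arithmetic data fixed in the construction.

Let $E=\Q(e^{2\pi i/4n})$, let $F$ be its maximal totally real subfield, and put $f=[F:\Q]$. Thus $E$ is a CM field containing $\Q(i)$ and the $n$-th roots of unity. We denote by $\A$ and $\A_{\rm fin}$ the adeles and the finite adeles of $F$. For a finite place $v$ of $F$, $q_v$ is the cardinality of the residue field and $\varpi_v$ is a uniformizer.

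We use two classical theorems (\cite{PR}, Theorems 5.5 and 7.12). If a connected reductive $F$-group $G$ is compact at the infinite places, then $G(F)\backslash G(\A)$ is compact. If moreover $G$ is absolutely almost simple and simply connected, and $G(F_v)$ is not compact, then $G(F)G(F_v)$ is dense in $G(\A)$ (strong approximation).

Finally, let $K=\GL_n(\cO_{F_v})$ and let $a\in\Z^n$. By Macdonald's formula \cite{Mac}, the double coset of $\varpi_v^a=\diag(\varpi_v^{a_1},\dots,\varpi_v^{a_n})$ satisfies
\begin{equation}\label{cosets}
q_v^{w(a)}\le\#(K\varpi_v^aK/K)\le n!\,q_v^{w(a)},\qquad w(a)=\sum_{i<j}|a_i-a_j|.
\end{equation}
The same count holds in $\SL_n$ when $\sum a_i=0$.

\section{Division algebras and the rational points of $\U(n)$}\label{sec-rational}

In this section we put a rational structure on $\U(n)$ in which the difference of two distinct rational points is always invertible.

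\subsection{The algebra $D$ and its involution}

Fix a finite place of $F$ which splits in $E$ into two places $\lambda$ and $\bar\lambda$. By the Brauer--Hasse--Noether theorem there is a central division algebra $D$ of degree $n$ over $E$ with invariants $1/n$ at $\lambda$, $-1/n$ at $\bar\lambda$, and $0$ elsewhere.

\begin{lem}\label{involution}
There are an involution $x\mapsto x^*$ of $D$, inducing complex conjugation on $E$, and an isomorphism $D\otimes_\Q\R\simeq M_n(\C)^f$ which carries $*$ to $\dagger$.
\end{lem}

\begin{proof}
The invariant of the corestriction of $D$ at a place of $F$ is the sum of the invariants of $D$ above that place, hence is zero. By Albert's theorem (\cite{KMRT}, Theorem 3.1), $D$ has an involution $\tau$ inducing complex conjugation on $E$. On $D\otimes\R\simeq M_n(\C)^f$ it has the form $\tau(x)=h^{-1}x^\dagger h$, with $h$ Hermitian and invertible.

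The element $h^{-1}$ is fixed by $\tau$, so it is a limit of $\tau$-fixed elements $a\in D$. For such $a$ the element $ha$ is Hermitian, and it is positive when $a$ is close to $h^{-1}$. The involution
\[
x^*=a^{-1}\tau(x)a=(ha)^{-1}x^\dagger(ha)
\]
then becomes $\dagger$ after conjugation by $(ha)^{1/2}$.
\end{proof}

Let $G$ be the $F$-group defined by $g^*g=1$. We embed $D$ in $M_n(\C)$ through the first of the $f$ factors, and set
\[
\Lambda=G(F)\subset\U(n).
\]
This subgroup is dense. Indeed it contains the Cayley transforms $(1-a)(1+a)^{-1}$ of the elements $a=-a^*$ of $D$, and these elements are dense among skew-Hermitian matrices.

\subsection{The height and the repulsion of rational points}

Intersecting a maximal order of $D$ with its image under $*$, we obtain a $*$-stable $\cO_E$-order $\cO$. Let $\widehat\cO=\cO\otimes\widehat\Z$, and let $K_{\rm fin}=G(\A_{\rm fin})\cap\widehat\cO=\prod_vK_v$. This is a compact open subgroup of $G(\A_{\rm fin})$.

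\begin{defn}
The height of $g\in G(\A_{\rm fin})$ is $H(g)=[\widehat\cO+g\widehat\cO:\widehat\cO]^{1/n}$.
\end{defn}

For $\gamma\in\Lambda$ this reads $H(\gamma)^n=[\cO+\gamma\cO:\cO]$.

\begin{lem}\label{height}
The height is bi-invariant under $K_{\rm fin}$, and one has $H(g^{-1})=H(g)$ and $H(gg')\le H(g)H(g')$.
\end{lem}

\begin{proof}
Write $L=\widehat\cO$. The invariance holds because $K_{\rm fin}$ stabilizes $L$. The reduced norm of $g$ has norm $1$ from $E$ to $F$, so left multiplication by $g$ preserves Haar measure. Hence
\[
[L+gL:L]=[g^{-1}L+L:g^{-1}L]=[g^{-1}L+L:L].
\]
Finally,
\[
[L+gg'L:L]\le[L+gL+gg'L:L+gL]\,[L+gL:L]\le[gL+gg'L:gL]\,[L+gL:L],
\]
and the last product is $H(g')^nH(g)^n$.
\end{proof}

Everything that follows rests on the next inequality.

\begin{prop}\label{repulsion}
For distinct $\gamma,\gamma'\in\Lambda$ one has
\[
\|\gamma-\gamma'\|\ge2^{1-f}\bigl(H(\gamma)H(\gamma')\bigr)^{-1/2n}.
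\]
\end{prop}

\begin{proof}
Let $x=\gamma-\gamma'$, with components $x_1,\dots,x_f\in M_n(\C)$. Since $D$ is a division algebra, $x$ is invertible and $x\cO$ is a full lattice in $D\otimes\R$. Its covolume is $\prod_j|\det x_j|^{2n}$ times that of $\cO$.

On the other hand $x\cO$ is contained in the lattice $\cO+\gamma\cO+\gamma'\cO$, in which $\cO$ has index at most $H(\gamma)^nH(\gamma')^n$. Comparing covolumes gives
\[
\prod_{j=1}^f|\det x_j|^2\ge\bigl(H(\gamma)H(\gamma')\bigr)^{-1}.
\]
Each $x_j$ is a difference of two unitary matrices, so $|\det x_j|\le2^n$. For the first component we use $|\det x_1|\le\|\gamma-\gamma'\|^n$, and the result follows.
\end{proof}

\subsection{Counting points through adele classes}

Let $\mathcal P$ be the set of finite places $v$ of $F$ which split in $E$ and for which the completion $\cO_v$ is isomorphic to $M_n(\cO_{F_v})\times M_n(\cO_{F_v})$. It contains all but finitely many split places. At $v\in\mathcal P$ the involution exchanges the two factors, and we may choose coordinates in which $(x,y)^*=({}^ty,{}^tx)$. The map $g\mapsto(g,{}^tg^{-1})$ then identifies $\GL_n(F_v)$ with $G(F_v)$, and $\GL_n(\cO_{F_v})$ with $K_v$.

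For $g=\varpi_v^a$, the two factors contribute $q_v^{\,n\sum\max(-a_i,0)}$ and $q_v^{\,n\sum\max(a_i,0)}$ to the index which defines the height. Thus
\begin{equation}\label{localheight}
H(g)=q_v^{\,|a_1|+\dots+|a_n|},\qquad\forall g\in K_v\varpi_v^aK_v.
\end{equation}

We can now prove the first part of Theorem 1.

\begin{thm}\label{count}
For $X\ge1$, the set $\{\gamma\in\Lambda\mid H(\gamma)\le X\}$ is $2^{1-f}X^{-1/n}$-separated and has cardinality $N(X)\asymp X^n$.
\end{thm}

\begin{proof}
The separation is Proposition \ref{repulsion}. Since $\U(n)$ has dimension $n^2$, it implies $N(X)\ll X^n$.

For the lower bound we first count cosets in $G(\A_{\rm fin})/K_{\rm fin}$. At $v\in\mathcal P$, take $a=(\pm1,0,\dots,0)$. By \eqref{cosets} and \eqref{localheight} this gives at least $2q_v^{n-1}$ cosets of height $q_v$. If $\fm$ is a product of $\omega(\fm)$ distinct primes of $\mathcal P$, we obtain in this way at least $2^{\omega(\fm)}({\rm N}\fm)^{n-1}$ cosets of height ${\rm N}\fm$. Different ideals give different cosets.

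The series
\[
\sum_\fm2^{\omega(\fm)}({\rm N}\fm)^{-s}=\prod_{v\in\mathcal P}(1+2q_v^{-s})
\]
is the product of $\zeta_E(s)$ and a function which is holomorphic for $\Re s>1/2$ and positive at $s=1$. By the Wiener--Ikehara theorem, $\sum_{{\rm N}\fm\le X}2^{\omega(\fm)}\sim cX$ with $c>0$. Summing over $X/2<{\rm N}\fm\le X$, we find $\gg X^n$ cosets of height at most $X$, for large $X$.

The double quotient $\Lambda\backslash G(\A_{\rm fin})/K_{\rm fin}$ is finite. Let $g_1,\dots,g_h$ be representatives and let $C=\max H(g_j)$. Every coset can be written $\gamma g_jK_{\rm fin}$ with $\gamma\in\Lambda$. If its height is at most $X$, then $H(\gamma)\le CX$ by Lemma \ref{height}. The pair $(\gamma,j)$ determines the coset, so $h\,N(CX)\gg X^n$. For bounded $X$ it suffices to note that $N(X)\ge1$.
\end{proof}

\begin{rem}
The division algebra cannot be replaced by $M_n(E)$ when $n\ge2$. In that case the matrices $\diag(z,1,\dots,1)$ already give $\gg X$ points of height at most $X$ on a single circle. Two of them are then at distance $\ll X^{-1}$.
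\end{rem}

\section{Khintchine's theorem on $\U(n)$}\label{sec-khintchine}

In this section we show that optimal separation supplies the quasi-independence needed in the Borel--Cantelli lemma. For a non-increasing function $\psi:[1,\infty)\to(0,\infty)$, let $W(\psi)$ be the set of $u\in\U(n)$ such that $\|u-\gamma\|<\psi(H(\gamma))$ for infinitely many $\gamma\in\Lambda$.

By Theorem \ref{count} we may fix $T>1$ so large that the shells
\[
B_j=\{\gamma\in\Lambda\mid T^{j-1}<H(\gamma)\le T^j\},\qquad j\ge1,
\]
satisfy $\#B_j\asymp T^{jn}$. The integral in Theorem 1(ii) converges if and only if the series
\begin{equation}\label{series}
\sum_jT^{jn}\psi(T^j)^{n^2}
\end{equation}
converges.

\begin{lem}\label{positive}
There is a constant $c_0>0$, independent of $\psi$, such that $\mu(W(\psi))\ge c_0$ whenever \eqref{series} diverges.
\end{lem}

\begin{proof}
Put $s_j=2^{1-f}T^{-j/n}$ and $r_j=\min(\psi(T^j),s_j/2)$. The sequence $r_j$ is non-increasing. Let $A_j$ be the union of the open balls of radius $r_j$ centered on $B_j$. These balls are disjoint, so
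\[
\mu(A_j)\asymp T^{jn}r_j^{n^2}\asymp\min\bigl(T^{jn}\psi(T^j)^{n^2},1\bigr).
\]
Hence $\sum\mu(A_j)=\infty$. Moreover $\limsup A_j\subset W(\psi)$.

Let $j<l$. The sets $B_j$ and $B_l$ are disjoint and their union is $s_l$-separated. If $2r_j\le s_l$, it follows that $A_j\cap A_l=\emptyset$. Otherwise, consider the balls of $A_l$ which meet a given ball of $A_j$. Their centers are $s_l$-separated and lie in a ball of radius $2r_j>s_l$, so there are $\ll(r_j/s_l)^{n^2}\ll r_j^{n^2}T^{ln}$ of them. In both cases
\[
\mu(A_j\cap A_l)\le C\,\mu(A_j)\,\mu(A_l),
\]
with $C$ independent of $\psi$. The Kochen--Stone inequality \cite{KS} now gives
\[
\mu(\limsup A_j)\ge\limsup_{J\to\infty}\frac{\bigl(\sum_{j\le J}\mu(A_j)\bigr)^2}{\sum_{j,l\le J}\mu(A_j\cap A_l)}\ge\frac1C.\qedhere
\]
\end{proof}

\begin{thm}
One has $\mu(W(\psi))=0$ if \eqref{series} converges, and $\mu(W(\psi))=1$ if it diverges.
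\end{thm}

\begin{proof}
In the convergent case, the balls attached to the elements of $B_j$ have total measure $\ll T^{jn}\psi(T^{j-1})^{n^2}$, and the Borel--Cantelli lemma applies.

In the divergent case let $\psi_m(X)=\psi(mX)$ for integers $m\ge1$. The integral diverges for each $\psi_m$, and the sets $W(\psi_m)$ decrease with $m$. By Lemma \ref{positive} their intersection $W$ has measure at least $c_0$.

Let $\gamma_0\in\Lambda$ and let $m_0\ge H(\gamma_0)$ be an integer. Submultiplicativity of the height gives $\gamma_0W(\psi_{mm_0})\subset W(\psi_m)$. So $W$ is invariant under $\Lambda$. A dense subgroup of a compact group acts ergodically by translations, hence $\mu(W)=1$. Since $W\subset W(\psi)$, this ends the proof.
\end{proof}

\section{Localization at one prime and the gate sets}\label{sec-gates}

From now on $n\ge2$. Let $G^1\subset G$ be the subgroup of reduced norm $1$. Fix $\fp\in\mathcal P$ above a prime $p$ which splits completely in $E$, so that $G^1(F_\fp)=\SL_n(\Q_p)$. We set
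\[
\Gamma=\{\gamma\in G^1(F)\mid\gamma\in K_v\text{ for all finite }v\ne\fp\}.
\]
This is a cocompact lattice in $\SL_n(\Q_p)$, and is therefore finitely generated. It is dense in $\SU(n)$ by strong approximation.

Let $K=\SL_n(\Z_p)$ and $t=\diag(p,1,\dots,1,p^{-1})$. On $\SL_n(\Q_p)$ we use the length $\ell=\log_pH$. It is symmetric and subadditive, and $\ell(t^m)=2m$ for $m\ge0$. For $\gamma\in\Gamma$ the global height is $p^{\ell(\gamma)}$. Choose a compact set $\Omega$ with
\[
K\subset\Omega=\Omega K,\qquad\Gamma\Omega=\SL_n(\Q_p),
\]
and let $b$ be the maximum of $\ell$ on $\Omega$.

\begin{defn}\label{gates}
Given $\varepsilon>0$, fix an integer $r\ge\max(1,b/\varepsilon)$ so large that the finite set
\[
\widetilde S=\{\gamma\in\Gamma\mid\ell(\gamma)\le2r+2b\}
\]
generates $\Gamma$. We let $S$ be the image of $\widetilde S$ in $\PU(n)$, and we put $P=p^{2(n-1)r}$.
\end{defn}

By construction $S$ is a gate set, and
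\begin{equation}\label{wordheight}
H(\gamma)\le P^{(1+\varepsilon)k/(n-1)},\qquad\forall\gamma\in\widetilde S^k.
\end{equation}

\subsection{The growth of $S^k$}

The next lemma shows that words reach every point of the double coset of $t^{rk}$, up to a bounded error.

\begin{lem}\label{growth}
Let $k\ge1$.
\begin{enumerate}
\item[(i)] One has $Kt^{rk}K\subset\widetilde S^k\Omega$ and $\Gamma\cap Kt^{rk}K\subset\widetilde S^k$.
\item[(ii)] One has $P^k\ll N_k\ll k^nP^{(1+\varepsilon)k}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that $xt^{rk}\in\gamma\Omega$, with $x\in K$ and $\gamma\in\Gamma$. For $0\le j\le k$ write $xt^{rj}=\gamma_j\omega_j$ with $\gamma_j\in\Gamma$ and $\omega_j\in\Omega$, taking $\gamma_0=1$ and $\gamma_k=\gamma$. Then
\[
\gamma_{j-1}^{-1}\gamma_j=\omega_{j-1}t^r\omega_j^{-1}
\]
has length at most $2r+2b$. Hence $\gamma\in\widetilde S^k$. Both inclusions follow, since $K\subset\Omega=\Omega K$.

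(ii) By \eqref{cosets} the set $Kt^{rk}K$ contains at least $P^k$ cosets of $K$. Each translate $\gamma\Omega$ contains a fixed finite number of cosets, and the map $\Gamma\to\PU(n)$ is at most $n$-to-one. So (i) gives the lower bound.

For the upper bound, an element of $\widetilde S^k$ lies in one of $\ll k^n$ double cosets $Kp^aK$ with $\sum|a_i|\le2r(1+\varepsilon)k$. Since $w(a)\le(n-1)\sum|a_i|$, each of them contains $\ll P^{(1+\varepsilon)k}$ cosets of $K$. Each coset contains at most $\#(\Gamma\cap K)<\infty$ elements of $\Gamma$.
\end{proof}

\subsection{Separation in $\PU(n)$}

It is at this point that we use the roots of unity in $E$.

\begin{lem}\label{projective}
If $\gamma,\gamma'\in\Gamma$ have distinct images in $\PU(n)$, then
\[
\operatorname{dist}(\gamma,\gamma')\ge\tfrac13\,2^{1-f}\bigl(H(\gamma)H(\gamma')\bigr)^{-1/2n}.
\]
\end{lem}

\begin{proof}
Let $\eta=\|\gamma-z\gamma'\|$ with $|z|=1$. The eigenvalues of the unitary matrix $z\gamma^{-1}\gamma'$ are within $\eta$ of $1$, and their product is $z^n$. Thus $|z^n-1|\le n\eta$, and there is an $n$-th root of unity $\zeta$ with $|z-\zeta|\le\pi\eta/2$. It follows that $\|\gamma-\zeta\gamma'\|\le3\eta$.

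Now $\zeta$ is a unit of $\cO_E$ with $\zeta\bar\zeta=1$. So $\zeta\gamma'$ belongs to $\Lambda$ and has the same height as $\gamma'$. It differs from $\gamma$ by hypothesis, and Proposition \ref{repulsion} applies.
\end{proof}

We can now state Theorem 2 in a more precise form.

\begin{thm}
For the gate set of Definition \ref{gates} one has
\[
\delta_k\gg N_k^{-(1+\varepsilon)/(n(n-1))},\qquad\forall k\ge1.
\]
In particular $\sigma(S)\le(1+\varepsilon)(n+1)/n$.
\end{thm}

\begin{proof}
Lemma \ref{projective} and \eqref{wordheight} give $\delta_k\gg P^{-(1+\varepsilon)k/(n(n-1))}$, and $P^k\ll N_k$ by Lemma \ref{growth}. For the last assertion, note that $d/(n(n-1))=(n+1)/n$.
\end{proof}

\begin{rem}
The factor $(n+1)/n$ has a simple origin. All primes together provide $X^n$ points of height at most $X$, whereas a single prime provides only $X^{n-1+o(1)}$. The spacing $X^{-1/n}$ leaves room for $X^{(n^2-1)/n}$ points in $\PU(n)$.
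\end{rem}

\section{The hole at the identity and the covering exponents}\label{sec-cover}

The identity has height $1$, so it repels the other words more strongly than they repel each other. This gives Theorem 3(i).

\begin{prop}
One has $\rho_k\gg N_k^{-(1+\varepsilon)/(2n(n-1))}$. In particular
\[
\kappa(S)\ge\frac1{1+\varepsilon}\cdot\frac{2n}{n+1}.
\]
\end{prop}

\begin{proof}
Let $\eta_k$ be the distance from $1$ to $S^k\setminus\{1\}$. By Lemma \ref{projective}, \eqref{wordheight} and Lemma \ref{growth},
\[
\eta_k\gg P^{-(1+\varepsilon)k/(2n(n-1))}\gg N_k^{-(1+\varepsilon)/(2n(n-1))}.
\]
Since $\PU(n)$ is connected, it has a point at distance exactly $\eta_k/2$ from $1$. This point is at distance at least $\eta_k/2$ from every element of $S^k$.
\end{proof}

For the upper bounds we use the following known case of the Ramanujan conjecture.

\begin{fact}\label{ramanujan}
Let $n$ be an odd prime, and let $\pi$ be an irreducible automorphic representation of $G(\A)$. Then its component $\pi_\fp$, a representation of $\GL_n(\Q_p)$, is either one-dimensional or tempered.
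\end{fact}

Indeed, by the base change theorem of Clozel and Labesse \cite{Cl,CL} and the Jacquet--Langlands correspondence, $\pi$ transfers to a discrete automorphic representation $\Pi$ of $\GL_n$ over $E$, compatibly at $\fp$. We refer to \cite{HT}, Theorems VI.1.1 and VI.2.1, and to \cite{CHT}, \S3.3 for the definite groups considered here. As $n$ is prime, $\Pi$ is a character or is cuspidal. In the second case it is conjugate self-dual, regular algebraic and square-integrable at $\lambda$, hence tempered at all finite places by \cite{HT}, Corollary VII.1.11.

The deduction below is the standard spectral argument of \cite{LPS,PS}.

\begin{lem}\label{exceptional}
Let $n$ be an odd prime. For $0<\rho\le1$, let $Z(k,\rho)$ be the set of $u\in\SU(n)$ at distance at least $\rho$ from $\widetilde S^k$. There is a constant $a$, depending only on $n$, such that
\[
\mu(Z(k,\rho))\ll k^aP^{-k}\rho^{-d}.
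\]
\end{lem}

\begin{proof}
Let $Y=\Gamma\backslash(\SU(n)\times\SL_n(\Q_p))$. By strong approximation $L^2(Y)$ embeds in $L^2(G^1(F)\backslash G^1(\A))$, and its only $\SL_n(\Q_p)$-invariant vectors are the constants.

The quotient $G^1(F)\backslash G^1(\A)$ is a closed subspace of the compact space $G(F)\backslash G(\A)$, so restrictions of automorphic forms on $G$ are dense among its continuous functions. Hence each automorphic representation of $G^1$ occurs in the restriction of one of $G$. By Fact \ref{ramanujan}, the orthogonal complement $L^2_0(Y)$ of the constants is a tempered representation of $\SL_n(\Q_p)$.

On right $K$-invariant functions, consider the operator
\[
A\phi(y)=\int_K\phi(y\,x\,t^{rk})\,dx.
\]
Its norm on $L^2_0(Y)^K$ is at most the value $\Xi(t^{rk})$ of the Harish-Chandra function. By \cite{Mac} one has $\Xi(t^{rk})^2\ll k^aP^{-k}$.

Let $\phi$ be the characteristic function of the image in $Y$ of $B(1,\rho)\times K$. The map $\SU(n)\times K\to Y$ has fibers of cardinality $\#(\Gamma\cap K)$, so the mean $m$ of $\phi$ satisfies $m\asymp\rho^d$.

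Suppose that $A\phi(\Gamma(u,1))>0$. Then there are $\gamma\in\Gamma$ and $x\in K$ with $\|u-\gamma\|<\rho$ and $\gamma^{-1}xt^{rk}\in K$. By Lemma \ref{growth}(i), $\gamma\in\widetilde S^k$. Therefore $A\phi$ vanishes on the image of $Z(k,\rho)\times K$, and
\[
m^2\,\mu(Z(k,\rho))\ll\|A\phi-m\|_2^2\le\Xi(t^{rk})^2\,m.
\]
Dividing by $m^2$ gives the result.
\end{proof}

The next statement completes the proof of Theorem 3.

\begin{thm}
If $n$ is an odd prime, then $\kappa_0(S)\le1+\varepsilon$ and $\kappa(S)\le2(1+\varepsilon)$.
\end{thm}

\begin{proof}
The projection $\SU(n)\to\PU(n)$ preserves Haar measure and does not increase distances, so we may work in $\SU(n)$.

Let $\alpha>1+\varepsilon$ and $\rho=N_k^{-1/(\alpha d)}$. Lemmas \ref{growth}(ii) and \ref{exceptional} give
\[
\mu(Z(k,\rho))\ll k^{a+n}P^{-k+(1+\varepsilon)k/\alpha}\longrightarrow0.
\]
Hence $\kappa_0(S)\le1+\varepsilon$.

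Now take $\rho=\rho_k/2$. Some point of $\SU(n)$ is at distance at least $2\rho$ from $\widetilde S^k$, so $Z(k,\rho)$ contains a ball of radius $\rho$. Lemma \ref{exceptional} then gives $\rho_k^{2d}\ll k^aP^{-k}$. Together with the upper bound for $N_k$ in Lemma \ref{growth}(ii), this yields $\kappa(S)\le2(1+\varepsilon)$.
\end{proof}

\end{document}
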